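\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\br}[1]{\langle #1\rangle}
\DeclareMathOperator{\Av}{Av}

\begin{document}

\title[Weak-strong uniqueness for renormalized solutions]
{Cauchy problem for the inhomogeneous Landau and non-cutoff Boltzmann equations: weak-strong uniqueness of renormalized solutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
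We prove weak-strong uniqueness for the renormalized solutions with defect measure of the spatially inhomogeneous Landau equation, for all potentials from Coulomb to Maxwellian molecules, and of the non-cutoff Boltzmann equation, for all inverse power laws. It follows from a stability estimate in weighted $L^1$ which uses only the mass and the energy of the weak solution and allows vacuum. We also show that every renormalized solution with a bounded, decaying datum stays bounded for a short time, and we justify the Landau approximation for large data with an explicit rate.
\end{abstract}

\maketitle

\section{Introduction}\label{S1}

We consider the Cauchy problem
\begin{equation}\label{eq}
\T f:=\partial_tf+v\cdot\nabla_xf=Q(f,f),\qquad f|_{t=0}=f_0\ge0,
\end{equation}
where $v\in\R^3$ and $x\in\Omega=\mathbb T^3$ or $\R^3$. We write $z=v-v_*$ and $F_*=F(v_*)$. The collision operator is one of the following.

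\smallskip\noindent
{\bf (L)} The Landau operator, with $-3\le\gamma\le0$:
\[
Q_L(F,G)=\nabla_v\cdot\int a(z)\big(F_*\nabla G-(\nabla F)_*G\big)dv_*,\qquad
a(z)=|z|^\gamma(|z|^2I-z\otimes z).
\]
The endpoints are the Coulomb potential and the Maxwellian molecules.

\smallskip\noindent
{\bf (B)} The Boltzmann operator, with $-3\le\gamma\le2$:
\[
Q_B(F,G)=\iint|z|^\gamma b(\theta)(F'_*G'-F_*G)\,d\sigma dv_*,\qquad
v',v_*'=\frac{v+v_*}2\pm\frac{|z|}2\sigma .
\]
Here $\cos\theta=\sigma\cdot z/|z|$, the kernel $b\ge0$ is supported as usual in $(0,\pi/2]$, and
\begin{equation}\label{b}
\Lambda_b=\sup_{r>0}\ r^{\max(\gamma,0)}\int_{\mathbb S^2}b(\theta)\min(\theta^2,r^{-2})\,d\sigma<\infty .
\end{equation}
If $b\sim\theta^{-2-2s}$ with $0<s<1$, this means $\gamma+2s\le2$. All inverse power laws satisfy it. Primes always refer to the collision, and dots denote derivatives of functions of one variable.

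\smallskip
Both equations are expected to regularize their weak solutions. In the homogeneous case with Maxwellian molecules, the Landau equation has a Gelfand-Shilov smoothing effect \cite{MPX}, and Li and Xu \cite{LX} proved that this persists for data in Shubin spaces of negative index.

In the inhomogeneous case there are two separate theories. Smooth solutions exist for short times, or globally for special data \cite{Guo,GrS,HST1,GS}, and they have a developed regularity theory \cite{GIMV,HS,IS}. For general large data, the only known global solutions are the renormalized solutions with defect measure of Villani \cite{V96} and Alexandre-Villani \cite{AV1,AV2}, which build on \cite{DL,L1}. They satisfy only an inequality.

The basic question linking the two theories is whether a renormalized solution must coincide with the smooth solution while the latter exists. Under angular cutoff, Lions \cite{L2} obtained such a principle. To our knowledge it has remained open for the Landau equation and for the Boltzmann equation without cutoff. The known inhomogeneous uniqueness theorems, from \cite{AMUXY,HST2,HW} to the recent \cite{W}, require the competing solution to be bounded or to have Sobolev regularity. Neither is known for a renormalized solution, for which even $Q(f,f)$ is not known to be a distribution. We answer this question here.

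To state the result, set $a_F=a*F$, $c_F=c*F$ and $k=\cos\frac\theta2$. In case (L), let
\[
\cL_F\varphi=a_F:\nabla^2\varphi+2(\nabla\cdot a_F)\cdot\nabla\varphi,\qquad
c=\begin{cases}2(3+\gamma)|z|^\gamma,&\gamma>-3,\\ 8\pi\delta_0,&\gamma=-3.\end{cases}
\]
In case (B), where the azimuth of $\sigma$ is always integrated first, let
\[
\cL_F\varphi=\iint|z|^\gamma b\,F_*(\varphi'-\varphi)\,d\sigma dv_*,\qquad
c=\begin{cases}|z|^\gamma\int b\,(k^{-3-\gamma}-1)\,d\sigma,&\gamma>-3,\\ 4\pi\delta_0\int b\log(1/k)\,d\sigma,&\gamma=-3.\end{cases}
\]
For $\beta$ concave and $\varphi\ge0$, define the non-negative quantity
\[
\cD_\beta(f,\varphi)=\begin{cases}
-\int\varphi\,\ddot\beta(f)\,a_f\nabla_vf\cdot\nabla_vf\,dv&\text{(L)},\\[2pt]
\iiint|z|^\gamma b\,f_*\varphi'\big[\beta(f')+\dot\beta(f')(f-f')-\beta(f)\big]d\sigma dv_*dv&\text{(B)}.
\end{cases}
\]

\begin{definition}\label{def}
A measurable $f\ge0$ is a renormalized solution of \eqref{eq} on $[0,T]$ if the following two conditions hold.

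1) For a.e. $t$, $\iint f(t)\le\iint f_0<\infty$ and $\iint|v|^2f(t)\le\iint|v|^2f_0<\infty$.

2) For every smooth concave $\beta$ on $[0,\infty)$ which vanishes at $0$ and is constant near infinity, and every $0\le\varphi\in C_c^\infty([0,T)\times\Omega\times\R^3)$,
\begin{multline}\label{ren}
\iint\beta(f_0)\varphi(0)+\int_0^T\!\!\iint\Big[\beta(f)(\T\varphi+\cL_f\varphi)+c_f\big(f\dot\beta(f)-\beta(f)\big)\varphi\Big]\\
+\int_0^T\!\!\int_\Omega\cD_\beta(f,\varphi)\le0 .
\end{multline}
In case (L) it is understood that $\min(f,n)\in H^1_{\rm loc}(\R^3_v)$ for all $n$ and a.e. $(t,x)$.
\end{definition}

This is the weak form of $\T\beta(f)\ge\dot\beta(f)Q(f,f)$. The gap in the inequality is the defect measure. The solutions of \cite{AV1,AV2} satisfy Definition \ref{def}; see the Appendix. We use the norms
\[
|F|_j=\int\br v^j|F|\,dv,\qquad\|f\|_j=\int_\Omega|f|_j\,dx,\qquad[G]=\|\br v^8G\|_{H^2(\R^3_v)},
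\]
and $L^1_j$ is the space with norm $\|\cdot\|_j$. Let $\cX_T$ be the set of functions $g\ge0$ such that
\[
g\in C([0,T];L^1_4),\quad\T g\in L^1(0,T;L^1_2),\quad
K_g(t):=\operatorname*{ess\,sup}_{x}\,[g(t,x)]\in L^1(0,T).
\]
The main result is the following.

\begin{theorem}\label{main}
In cases (L) and (B), let $f$ be a renormalized solution of \eqref{eq} on $[0,T]$. Let $g\in\cX_T$ and $R=\T g-Q(g,g)$. Then for a.e. $t$,
\begin{equation}\label{stab}
\|f(t)-g(t)\|_2\le\Big(\|f_0-g(0)\|_2+3\int_0^t\|R\|_2\,ds\Big)\exp\Big(C\int_0^tK_g\,ds\Big),
\end{equation}
where $C$ depends only on $\gamma$ and on an upper bound for $\Lambda_b$. In particular, if \eqref{eq} has a solution $g\in\cX_T$, every renormalized solution equals $g$ on $[0,T]$.
\end{theorem}

The method also applies to data without any regularity.

\begin{theorem}\label{bdd}
In cases (L) and (B), let $\gamma\le0$, $\Omega=\mathbb T^3$ and $q\ge10$. There is $C_q>0$ such that, if $f_0\le N\br v^{-q}$ and $T\le1/(2C_qN)$, every renormalized solution on $[0,T]$ has the following properties.

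1) It satisfies $f\le2N\br v^{-q}$, conserves mass and energy, and solves \eqref{eq} in the sense of distributions.

2) In case (L), if also $f_0\ge\delta>0$ on $\mathbb T^3\times B$ for some ball $B$, then $f$ is locally H\"older continuous on $(0,T_1)\times\mathbb T^3\times\R^3$ for some $T_1>0$.
\end{theorem}

Finally, \eqref{stab} is uniform in the grazing collision limit.

\begin{theorem}\label{graz}
Let $-3\le\gamma\le0$, and let $g\in\cX_T$ solve the Landau equation, with
$A=\int_0^T\!\int_\Omega|g|_6\,\|\br v^{10}g\|_{H^4_v}\,dxdt<\infty$. Suppose that
\begin{equation}\label{norm}
\int b\sin^2\tfrac\theta2\,d\sigma=4,\qquad\text{and set}\qquad\varepsilon_b=\int b\sin^4\tfrac\theta2\,d\sigma .
\end{equation}
Then every renormalized solution $f$ of the Boltzmann equation with kernel $|z|^\gamma b$ and datum $g(0)$ satisfies
\[
\|f(t)-g(t)\|_2\le CA\,\varepsilon_b\exp\Big(C\int_0^tK_g\,ds\Big)\quad\text{for a.e. }t\le T,
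\]
where $C$ depends only on $\gamma$.
\end{theorem}

\begin{remark}\rm
1) Theorem \ref{main} requires no lower bound on $f$ or $g$, and no $x$-derivative of $g$ enters the constant.

2) On $\mathbb T^3$, solutions in $\cX_T$ exist locally in time for large smooth data with Gaussian decay \cite{HST1}. They exist globally for smooth data near a Maxwellian \cite{Guo,GrS}, and for smooth, rapidly decaying homogeneous data \cite{GS}. These solutions are thus unique among renormalized solutions. For smooth data, every continuation criterion, such as those based on \cite{HST1,IS,GHS}, becomes a regularity criterion for renormalized solutions.

3) The entropy of $f$ does not enter \eqref{stab}. The estimate therefore passes to weak limits of solutions, and so to data which are measures.

4) Theorem \ref{bdd} places renormalized solutions among the bounded weak solutions, which are the starting point of the $C^\infty$ theory of \cite{HS}.

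5) For the Rutherford kernel, $\gamma=-3$ and $b$ is proportional to $\sin^{-4}\frac\theta2\,\one_{\theta\ge\theta_0}$. Then $\varepsilon_b=O(1/|\log\theta_0|)$, the inverse of the Coulomb logarithm. Convergence of renormalized solutions along a subsequence, without a rate, is proved in \cite{AV2}. Near equilibrium, a rate is obtained in \cite{HZ}.

6) We do not prove global regularity, and we say nothing about uniqueness or the defect measure after a possible singularity. The Landau equation with $\gamma>0$ is not covered. We also claim no new existence result for renormalized solutions.
\end{remark}

The following example returns to the setting of \cite{LX}. Let $\mu=(2\pi)^{-3/2}e^{-|v|^2/2}$ and $\mathcal H=-\Delta_v+|v|^2/4$, and let $Q^\alpha=\mathcal H^{-\alpha/2}L^2(\R^3)$ be the Shubin space.

\begin{example}\label{ex}
Consider (L) with $\gamma=0$ on $\mathbb T^3$. Let $f_0=f_0(v)\ge0$ have the mass, momentum and energy of $\mu$, and suppose $f_0/\sqrt\mu\in Q^\alpha$ for some $\alpha>0$. Then \eqref{eq} has exactly one global renormalized solution. It is independent of $x$, and $f(t)/\sqrt\mu$ belongs to the Gelfand-Shilov space $S^{1/2}_{1/2}(\R^3)$ for all $t>0$.
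\end{example}

There are two obstacles in the proof. First, no chain rule is known for renormalized solutions, so one cannot write an equation for a nonlinear function of $f-g$. We use instead that \eqref{ren} is linear in $\beta$ and in $\varphi$, and superpose these inequalities to reach $\min(f,g)$. Second, the inequality has only one sign, and the self-interaction of $(f-g)_+$ cannot be estimated. We never estimate it. A lower bound on $\min(f,g)$ controls $(f-g)_+$ through the mass and the energy.

The $L^1$ comparison with a smooth function follows Lions \cite{L2}. The superposition over levels is modelled on Kruzhkov's method \cite{K} and on the kinetic formulation \cite{LPT}. Weighted $L^1$ stability and comparison arguments for homogeneous equations appear in \cite{DM,GPV}, and polynomial barriers for classical solutions in \cite{HST2,GHS}.

Section \ref{S2} lists the properties of the collision operators and carries out the superposition. Section \ref{S3} estimates the excess of $f$ over a given function. The three theorems are proved in Section \ref{S4}, and the computations on the collision operators are in Section \ref{S5}. The Appendix treats Example \ref{ex} and the definition of solutions.

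\section{Collision operators and renormalization at a variable level}\label{S2}

In case (L), set $\cA_FG=a_F:\nabla^2G$. In case (B), set $\tau=\tan\frac\theta2\le1$ and $d\mathsf b=2\pi b\sin\theta\,d\theta$, and let $\Av$ denote the average over the unit vectors $\nu\perp z$. With $\sigma=\cos\theta\,z/|z|+\sin\theta\,\nu$ we have $\int b\,(\cdots)\,d\sigma=\int\Av(\cdots)\,d\mathsf b$. Define
\begin{equation}\label{A}
\cA_FG(v)=\iint F_*|z|^\gamma k^{-3-\gamma}\Av\big(G(v+\tau|z|\nu)-G(v)\big)\,d\mathsf b\,dv_* .
\end{equation}
In both cases
\begin{equation}\label{Q}
Q(F,G)=\cA_FG+c_FG .
\end{equation}
For (B) this is the cancellation lemma \cite{ADVW,AV1}. We take \eqref{Q} as the meaning of $Q(F,G)$; item (ii) below identifies it with the usual weak form. Throughout, $\psi=\br v^2$ and $s_-=\max(-s,0)$.

\begin{proposition}\label{ops}
The following hold in cases (L) and (B).

(i) If $\varphi\in C^2_c(\R^3)$, then $\int(|\cL_F\varphi|+|c_F\varphi|)\le C_\varphi|F|_2$ and $\int\cL_F\varphi=\int c_F\varphi$. The constant depends on $\varphi$ only through its support and its $C^2$ norm.

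(ii) We have $|\cA_FG|_2+|c_FG|_2+\int|G\,\cL_F\psi|\le C|F|_4[G]$. If the right side is finite and $\nabla^2\varphi$ is bounded, then $\int\varphi\,Q(F,G)=\int G\,\cL_F\varphi$.

(iii) If $0\le F\le G$ and $[G]<\infty$, then $\int F\,\cL_F\psi=0$.

(iv) If $F,G\ge0$ and $|F|_4[G]<\infty$, then $|Q(F,G)_-|_2\le C|F|_2[G]$.

(v) If $\gamma\le0$, $q\ge10$ and $0\le F\le\omega:=\br v^{-q}$, then $Q(F,\omega)\le C_q\,\omega$.

(vi) If $\gamma\le0$ and \eqref{norm} holds, then
\[
|Q_B(F,G)-Q_L(F,G)|_2\le C\varepsilon_b|F|_6\|\br v^{10}G\|_{H^4}.
\]
\end{proposition}

The proof is in Section \ref{S5}. The one-sided bound (iv) involves only the energy of $F$, even for hard potentials. By (i), the first line of \eqref{ren} converges absolutely. Hence the term $\cD_\beta$ is integrable too.

Fix $\epsilon>0$. Let $\Xi$ be smooth and convex, with $\Xi=0$ on $(-\infty,\epsilon]$ and $\dot\Xi=1$ on $[2\epsilon,\infty)$. Let $\eta\ge0$ be smooth, supported in $[0,\epsilon]$, with integral one. Then $\Theta=\Xi*\eta$ is convex and vanishes on $(-\infty,\epsilon]$. Moreover
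\begin{equation}\label{Theta}
0\le\dot\Theta\le1,\qquad0\le\Theta(s)\le s\,\dot\Theta(s).
\end{equation}
As $\epsilon\to0$, we have $\Theta(s)\to s_+$ and $\dot\Theta(s)\to\one_{s>0}$ for every $s$.

\begin{proposition}\label{level}
Let $f$ be a renormalized solution. Let $g$ be smooth on $[0,T]\times\Omega\times\R^3$, with $\{g\ge\epsilon\}$ compact. Let $\phi(v)\ge0$ be smooth, and set $u=g-f$. Then for a.e. $t$,
\begin{multline}\label{kato}
\iint\phi\,\Theta(u(t))\le\iint\phi\,\Theta(g(0)-f_0)\\
+\int_0^t\!\!\int_\Omega\Big\{\int\phi\Big[\dot\Theta(u)\T g-c_f\big(\Theta(u)+f\dot\Theta(u)\big)\Big]dv+I\Big\}dxds .
\end{multline}
In case (L), the function $I(s,x)$ satisfies
\begin{equation}\label{IL}
I\le\int\big[\Theta(u)\cL_f\phi-\phi\,\dot\Theta(u)\cA_fg\big]dv .
\end{equation}
In case (B), it is given by the absolutely convergent integral
\begin{equation}\label{IB}
\begin{gathered}
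I=\iiint f_*|z|^\gamma\Av(E)\,d\mathsf b\,dv_*dv,\\
E=\phi'\Theta(u')-\phi\,\Theta(u)+\phi'\dot\Theta(u')(f'-f).
\end{gathered}
\end{equation}
\end{proposition}

\begin{proof}
For $\lambda\ge\epsilon$ put
\[
\beta_\lambda(s)=\Xi(\lambda)-\Xi(\lambda-s),\qquad\varphi_\lambda=\phi\,\eta(g-\lambda).
\]
Each $\beta_\lambda$ is admissible. The $\varphi_\lambda$ are supported in $\{g\ge\epsilon\}$, are bounded in $C^2$, and vanish for $\lambda>\max g$.

Apply \eqref{ren} to $\beta_\lambda$ and $\zeta(t)\varphi_\lambda$, where $0\le\zeta\in C_c^\infty([0,T))$. The constant $\Xi(\lambda)$ contributes zero, by Proposition \ref{ops}(i). Now integrate in $\lambda$. Since $\Xi(\lambda-s)=0$ for $\lambda\le\epsilon$ and $s\ge0$, we have
\begin{equation}\label{conv}
\int_\epsilon^\infty\Xi^{(i)}(\lambda-s)\,\eta^{(j)}(r-\lambda)\,d\lambda=\Theta^{(i+j)}(r-s),\qquad s\ge0,\ r\in\R .
\end{equation}
Letting $\zeta$ tend to $\one_{[0,t]}$, we obtain \eqref{kato} with
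\[
I=\int_\epsilon^\infty\Big[\int\Xi(\lambda-f)\,\cL_f\varphi_\lambda\,dv-\cD_{\beta_\lambda}(f,\varphi_\lambda)\Big]d\lambda .
\]
Fubini's theorem applies by Proposition \ref{ops}(i) and the sign of $\cD_\beta$. It remains to compute $I$ at a fixed $(s,x)$.

{\it Case (L).} Expand $\cL_f\varphi_\lambda$ and use \eqref{conv}. With $\Theta$ and its derivatives evaluated at $u$,
\begin{multline*}
I=\int\Big[\Theta\,\cL_f\phi+2\dot\Theta\,a_f\nabla g\cdot\nabla\phi+\phi\,\dot\Theta\,\cL_fg\\
+\phi\,\ddot\Theta\,\big(a_f\nabla g\cdot\nabla g-a_f\nabla f\cdot\nabla f\big)\Big]dv .
\end{multline*}
The function $\dot\Theta(u)$ is bounded, compactly supported and in $H^1_v$. Also $a_f\in L^2_{\rm loc}\cap W^{1,1}_{\rm loc}$, because the same is true of $a$. Therefore
\begin{multline*}
0=\int\nabla\cdot(\phi\,\dot\Theta\,a_f\nabla g)=\int\Big[\dot\Theta\,a_f\nabla g\cdot\nabla\phi+\phi\,\ddot\Theta\,a_f\nabla g\cdot\nabla u\\
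+\phi\,\dot\Theta\,\big(\cA_fg+(\nabla\cdot a_f)\cdot\nabla g\big)\Big].
\end{multline*}
Subtracting twice this identity gives
\[
I=\int\big[\Theta\,\cL_f\phi-\phi\,\dot\Theta\,\cA_fg-\phi\,\ddot\Theta\,a_f\nabla u\cdot\nabla u\big]dv,
\]
and \eqref{IL} follows.

{\it Case (B).} By \eqref{conv}, the two terms of $I$ are integrals against $f_*|z|^\gamma b$ of
\[
\phi'\Theta(g'-f)-\phi\,\Theta(u)\qquad\text{and}\qquad
\phi'\big[\Theta(g'-f)-\Theta(u')+\dot\Theta(u')(f-f')\big].
\]
Both converge absolutely once $\Av$ is taken. The difference of the integrands is $E$.
\end{proof}

\section{The excess estimate for renormalized solutions}\label{S3}

For a renormalized solution $f$ and $g\in\cX_T$, write
\[
m=\min(f,g),\qquad d=(g-f)_+,\qquad e=(f-g)_+,
\]
so that $f=m+e$ and $g=m+d$. Define
\[
Z(t)=\|f_0\|_2-\|m(t)\|_2,\qquad Z_0=\|(f_0-g(0))_+\|_2 .
\]
Condition 1) of Definition \ref{def} gives
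\begin{equation}\label{eZ}
\|e(t)\|_2=\|f(t)\|_2-\|m(t)\|_2\le Z(t).
\end{equation}
In the next estimate, $g$ need not satisfy any equation.

\begin{proposition}\label{excess}
For every renormalized solution $f$, every $g\in\cX_T$ and a.e. $t$,
\begin{equation}\label{exc}
Z(t)\le Z_0+\int_0^t\big\|\big(Q(m,g)-\T g\big)_+\big\|_2\,ds+C\int_0^tK_g\,Z\,ds .
\end{equation}
\end{proposition}

We first separate the collisions whose partner belongs to the excess $e$.

\begin{lemma}\label{split}
In Proposition \ref{level}, suppose that $\phi=\psi$ and $g\in\cX_T$. Then for a.e. $(s,x)$,
\[
I\le\int\big[\Theta(u)\cL_m\psi-\psi\,\dot\Theta(u)\cA_mg\big]dv+C|e|_2[g].
\]
\end{lemma}

This lemma is also proved in Section \ref{S5}.

\begin{proof}[Proof of Proposition \ref{excess}]
{\it Step 1.} Suppose that $g$ is smooth and tends to $0$ at infinity in $(x,v)$, uniformly in $t$. Use \eqref{kato} with $\phi=\psi$, Lemma \ref{split}, and $c_f\ge c_m\ge0$. By \eqref{Theta},
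\begin{equation}\label{byg}
0\le\Theta(u)\le\Theta(u)+f\dot\Theta(u)\le g .
\end{equation}
Hence the terms which depend on $\epsilon$ are dominated by
\[
\psi|\T g|+\psi\,c_mg+\psi|\cA_mg|+g|\cL_m\psi| .
\]
This function is integrable in $(s,x,v)$, by Proposition \ref{ops}(ii) and $m\le g$. Also $\Theta(u)+f\dot\Theta(u)\to g\one_{g>f}$. Letting $\epsilon\to0$ gives
\begin{multline*}
\|d(t)\|_2\le\|(g(0)-f_0)_+\|_2+\int_0^t\!\!\iint\Big[\psi\,\one_{g>f}\big(\T g-Q(m,g)\big)+d\,\cL_m\psi\Big]\\
+C\int_0^tK_g\|e\|_2\,ds .
\end{multline*}
By items (iii) and (ii) of Proposition \ref{ops},
\[
\int d\,\cL_m\psi\,dv=\int g\,\cL_m\psi\,dv=\int\psi\,Q(m,g)\,dv .
\]
Since $g\in C([0,T];L^1_4)$, we also have
\begin{equation}\label{massg}
\|g(t)\|_2=\|g(0)\|_2+\int_0^t\!\!\iint\psi\,\T g .
\end{equation}
Subtract \eqref{massg} from the inequality for $\|d(t)\|_2$, and use $m=g-d$. The result is
\[
Z(t)\le Z_0+\int_0^t\!\!\iint\psi\,\one_{f\ge g}\big(Q(m,g)-\T g\big)+C\int_0^tK_g\|e\|_2\,ds .
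\]
Together with \eqref{eZ}, this proves \eqref{exc}.

{\it Step 2.} Let $g\in\cX_T$ and $T'<T$. For small $\delta$ put
\[
g_\delta(t,x,v)=\int g(t+s,\,x+y+tw,\,v+w)\,\varrho_\delta(s,y,w)\,dsdydw,
\]
where $\varrho_\delta\ge0$ is a mollifier supported in $\{0<s<\delta,\ |y|,|w|<\delta\}$. This operation commutes with $\T$. The function $g_\delta$ satisfies the assumptions of Step 1 on $[0,T']$, because $\{g(t)\}$ is compact in $L^1$.

By continuity of translations, as $\delta\to0$,
\begin{gather*}
g_\delta\to g\ \text{ in }C([0,T'];L^1_4),\qquad\T g_\delta\to\T g\ \text{ in }L^1(0,T';L^1_2),\\
[g_\delta-g]\to0\ \text{ in }L^1_{\rm loc}([0,T']\times\Omega).
\end{gather*}
Moreover $K_{g_\delta}\le CK^\delta$, where $K^\delta$ is a mollification of $K_g$ and tends to $K_g$ in $L^1$.

Set $m_\delta=\min(f,g_\delta)$, so that $|m_\delta-m|\le|g_\delta-g|$. By Proposition \ref{ops}(ii),
\[
\|Q(m_\delta,g_\delta)-Q(m,g)\|_2\le CK^\delta\|g_\delta-g\|_4+C\int_\Omega|g|_4\,[g_\delta-g]\,dx .
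\]
Both terms tend to $0$ in $L^1(0,T')$. For the second, approximate $|g|_4$ in $C([0,T];L^1(\Omega))$ by a bounded function with compact support, and use $[g_\delta-g]\le CK^\delta+K_g$ on the remainder. We can therefore pass to the limit in \eqref{exc} along a sequence $\delta\to0$.
\end{proof}

\section{Uniqueness, smoothing effect and the Landau approximation}\label{S4}

\noindent{\bf Proof of Theorem \ref{main}.}
We have $Q(m,g)-\T g=-Q(d,g)-R$. Proposition \ref{ops}(iv) therefore gives
\[
\big\|\big(Q(m,g)-\T g\big)_+\big\|_2\le CK_g\|d\|_2+\|R\|_2 .
\]
Put $Y=Z+\|d\|_2$ and $r(t)=\int_0^t\|R\|_2$. The function $Y$ is bounded, and $\|f-g\|_2\le Y$ by \eqref{eZ}. Proposition \ref{excess} gives
\[
Z(t)\le Z_0+r(t)+C\int_0^tK_gY\,ds .
\]
By Proposition \ref{ops}(ii) and (iii), $\int\psi\,Q(g,g)\,dv=0$. So \eqref{massg} yields $\|g(t)\|_2\le\|g(0)\|_2+r(t)$. We also have the identities
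\[
Y(t)=2Z(t)+\|g(t)\|_2-\|f_0\|_2,\qquad 2Z_0+\|g(0)\|_2-\|f_0\|_2=\|f_0-g(0)\|_2 .
\]
Combining these facts,
\[
Y(t)\le\|f_0-g(0)\|_2+3r(t)+2C\int_0^tK_gY\,ds .
\]
Gronwall's lemma proves \eqref{stab}. \qed

\medskip\noindent{\bf Proof of Theorem \ref{bdd}.}
1) Take $g=N(t)\,\omega$ with $N(t)=N/(1-C_qNt)\le2N$. Since $q\ge10$, we have $g\in\cX_T$. Proposition \ref{ops}(v) gives
\[
Q(m,g)\le C_qN(t)^2\omega=\T g .
\]
Also $Z_0=0$, so $Z=0$ by \eqref{exc} and Gronwall's lemma. By \eqref{eZ}, $f\le g$ and $\|f(t)\|_2=\|f_0\|_2$. Hence both inequalities in condition 1) of Definition \ref{def} are equalities.

Now choose $\beta$ with $\beta(s)=s$ on $[0,2N]$. Then \eqref{ren} says that
\[
\ell(\varphi)=\iint f_0\varphi(0)+\int_0^T\!\!\iint f\,(\T\varphi+\cL_f\varphi)
\]
is non-positive for $\varphi\ge0$. Let $\chi_n=\chi(v/n)$, where $0\le\chi\in C_c^\infty$ equals $1$ near $0$. By conservation of mass, the bound $f\le2N\omega$ and \eqref{Lphi} below, $\ell(\zeta\chi_n)\to0$ for every $\zeta\in C_c^\infty([0,T))$.

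Given $\varphi\ge0$, choose $\zeta$ such that $\varphi\le\zeta\chi_n$ for all large $n$. Then $0\ge\ell(\varphi)\ge\ell(\zeta\chi_n)\to0$. Thus $\ell=0$, which is the distributional form of \eqref{eq}.

2) Let $\chi\in C_c^\infty(B)$ satisfy $0\le\chi\le1$, with $\chi=1$ on a smaller ball $B'$. By part 1), $|\cA_f(\delta\chi)|\le M$ for a constant $M>0$. Apply \eqref{kato} and \eqref{IL} with $\phi=1$ and $g=\delta\chi-Mt$. The right side of \eqref{kato} is non-positive. Letting $\epsilon\to0$ gives $f\ge g$. Thus $f\ge\delta/2$ on $\mathbb T^3\times B'$ for $t<T_1=\min(T,\delta/(2M))$.

Consequently $a_f$ is uniformly positive definite for $t<T_1$ and $v$ in any bounded set. Taking in \eqref{ren} a function $\beta$ with $\ddot\beta<0$ on $[0,2N]$, we get $\nabla_vf\in L^2_{\rm loc}$. So $f$ is a bounded weak solution of
\[
\T f=\nabla_v\cdot(a_f\nabla_vf)-(\nabla\cdot a_f)\cdot\nabla_vf+c_ff .
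\]
The matrix is locally uniformly elliptic, and the drift and the source are locally bounded. By the main theorem of \cite{GIMV}, any locally bounded solution of such an equation with $\nabla_vf\in L^2_{\rm loc}$ is locally H\"older continuous. \qed

\medskip\noindent{\bf Proof of Theorem \ref{graz}.}
By \eqref{norm}, $\Lambda_b=\int b\,\theta^2d\sigma$ is bounded by an absolute constant. Apply Theorem \ref{main} in case (B). The residual is $R=Q_L(g,g)-Q_B(g,g)$, and Proposition \ref{ops}(vi) gives $\int_0^T\|R\|_2\le CA\varepsilon_b$. \qed

\section{The technical computations}\label{S5}

We now prove Proposition \ref{ops} and Lemma \ref{split}. Put $p=2+\min(\gamma,0)\in[-1,2]$. The norm $[G]$ controls $\br v^8G$ in $L^2\cap L^\infty$ and $\br v^8\nabla^2G$ in $L^2$. Since $|z|^p\in L^2_{\rm loc}$ and $|z|^{p-1}\in L^1_{\rm loc}$, separating $|z|\le1$ from $|z|>1$ gives
\begin{gather}
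\int\psi\Big\{|z|^p|\nabla^2G|+\big(|z|^p+|z|^{p-1}+c(z)\big)|G|\Big\}dv\le C\br{v_*}^2[G],\label{w2}\\
\int\psi\,\big(|z|^{\gamma+2}+|z|^{\gamma+1}\big)|G|\,dv\le C\br{v_*}^4[G].\label{w4}
\end{gather}
In case (B), the collision rule gives
\begin{equation}\label{geo}
\begin{gathered}
|v'-v|=|z|\sin\tfrac\theta2,\qquad\Av(v'-v)=-z\sin^2\tfrac\theta2,\\
\Av(\psi'-\psi)=(|v_*|^2-|v|^2)\sin^2\tfrac\theta2 ,
\end{gathered}
\end{equation}
and \eqref{b} gives
\begin{equation}\label{bz}
\int\theta^2d\mathsf b\le C\Lambda_b,\qquad|z|^\gamma\int\min(\theta^2|z|^2,1)\,d\mathsf b\le\Lambda_b|z|^p .
\end{equation}
In case (L), $\nabla\cdot a=-2|z|^\gamma z$. It follows that in both cases
\begin{gather}
|\cL_F\varphi(v)|\le C\int|F_*|\big(|z|^{\gamma+2}\|\nabla^2\varphi\|_\infty+|z|^{\gamma+1}|\nabla\varphi(v)|\big)dv_*,\label{Lphi}\\
\cL_F\psi(v)=\kappa\int F_*|z|^\gamma(|v_*|^2-|v|^2)\,dv_*,\label{Lpsi}
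\end{gather}
where $\kappa=4$ for (L) and $\kappa=\int\sin^2\frac\theta2\,d\mathsf b$ for (B). We also note that
\begin{equation}\label{diff}
\big||v_*|^2-|v|^2\big|\le|z|^2+2|v||z| .
\end{equation}

The next lemma is the regular change of variables of \cite{ADVW}.

\begin{lemma}\label{CV}
For fixed $v_*$ and $\theta$, and $H\ge0$ measurable,
\[
\int\Av H(v,v')\,dv=k^{-3}\int\Av H(v+\tau|z|\nu,\,v)\,dv .
\]
\end{lemma}

\begin{proof}
Put $z'=v'-v_*$. Then $|z'|=k|z|$. The directions of $z$ and $z'$ are uniformly distributed among the pairs of unit vectors making the angle $\theta/2$, and this distribution is symmetric. Given $z'$, the vector $z$ therefore runs uniformly over the circle $\{z'+\tau|z'|\nu:\nu\perp z'\}$. The radial change of variable gives the factor $k^{-3}$.
\end{proof}

In particular, let $0\le s\le1$ and $y=v+s\tau|z|\nu$. Applying the lemma with $s\tau$ in place of $\tau$, we get for $h\ge0$
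\begin{equation}\label{push}
\int\Av h(y)\,dv\le\int h,\qquad|z|\le|y-v_*|\le\sqrt2\,|z| .
\end{equation}

In case (B), write $\cA=\cA^0+\cA^+-\cA^-$. Here $\cA^0$ is the part of \eqref{A} where $\tau|z|\le1$. On the region $\tau|z|>1$, the part $\cA^+$ contains $G(v+\tau|z|\nu)$ and the part $\cA^-$ contains $G(v)$. In case (L), set $\cA^0=\cA$ and $\cA^\pm=0$.

\begin{lemma}\label{Abound}
We have
\[
|\cA^0_FG|_2+|\cA^-_FG|_2\le C|F|_2[G],\qquad|\cA^+_FG|_2\le C|F|_4[G].
\]
In case (B), these bounds hold with the absolute value placed directly outside $\Av$.
\end{lemma}

\begin{proof}
Case (L) is \eqref{w2}. In case (B), we may assume by density that $G$ is smooth. Since $\Av\nu=0$,
\[
\big|\Av\big(G(v+\tau|z|\nu)-G(v)\big)\big|\le\tau^2|z|^2\int_0^1\Av|\nabla^2G(y)|\,ds .
\]
If $\tau|z|\le1$, then $\psi(v)\le C\psi(y)$ and $\tau^2|z|^2\le\min(\theta^2|z|^2,1)$. Using \eqref{push} and then \eqref{bz},
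\[
|\cA^0_FG|_2\le C\iint|F_*|\,\psi(y)\,|y-v_*|^p|\nabla^2G(y)|\,dydv_* .
\]
Since $\one_{\tau|z|>1}\le\min(\theta^2|z|^2,1)$, we also have
\[
|\cA^-_FG|_2\le C\iint|F_*|\,\psi\,|z|^p|G|\,dvdv_* .
\]
Both are estimated by \eqref{w2}.

If $\tau|z|>1$ and $s=1$, then $\psi(v)\le C\tau^2|z|^2\psi(y)$. Hence
\[
|\cA^+_FG|_2\le C\iint|F_*|\,\psi(y)\,|y-v_*|^{\gamma+2}|G(y)|\,dydv_*,
\]
and \eqref{w4} applies.
\end{proof}

\noindent{\bf Proof of Proposition \ref{ops}.}

{\it The bounds in (i) and (ii).} The bounds in (ii) follow from Lemma \ref{Abound}, \eqref{w2}, \eqref{w4} and \eqref{Lphi}. In (i), only $\cL_F\varphi$ in case (B) needs an argument.

Collisions with $|v'-v|\le1$ contribute only when $v$ is within distance $1$ of the support of $\varphi$. By \eqref{geo} and \eqref{bz}, their contribution there is at most $C_\varphi\int|F_*|(|z|^p+|z|^{p-1})dv_*$. For $|v'-v|>1$, estimate $|\varphi|$ and $|\varphi'|$ separately by \eqref{bz}, using Lemma \ref{CV} for the second.

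{\it The identities in (i) and (ii).} In case (L), integrate by parts twice and use $c=-\nabla\cdot(\nabla\cdot a)$. In case (B), fix $v_*$, $\theta$ and $r>0$. Lemma \ref{CV} gives
\begin{multline*}
\int_{|z|>r}G\,|z|^\gamma\Av(\varphi'-\varphi)\,dv\\
=\int_{|z|>kr}\varphi\,|z|^\gamma k^{-3-\gamma}\Av\big(G(v+\tau|z|\nu)-G(v)\big)dv\\
+\int\varphi\,G\,|z|^\gamma\big(k^{-3-\gamma}\one_{|z|>kr}-\one_{|z|>r}\big)dv .
\end{multline*}
As $r\to0$, the last kernel tends to $(k^{-3-\gamma}-1)|z|^\gamma$ if $\gamma>-3$, and to $4\pi\log(1/k)\,\delta_0$ if $\gamma=-3$. The function $\varphi G$ is continuous. The other two integrals converge absolutely by the bounds above. Integrating against $F_*\,d\mathsf b\,dv_*$ proves the identity in (ii). The same computation with $G=1$ and $\varphi\in C_c^2$ proves the one in (i).

{\it (iii)} The kernel in \eqref{Lpsi} is antisymmetric. The double integral converges absolutely by \eqref{w4} and \eqref{diff}.

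{\it (iv)} If $F,G\ge0$, then $Q(F,G)\ge\cA^0_FG-\cA^-_FG$. Apply Lemma \ref{Abound}.

{\it (v)} We have $c_F\le C$, $\int F_*|z|^{\gamma+2}dv_*\le C\br v^2$ and $|\nabla^2\omega|\le C\br v^{-2}\omega$. This settles case (L).

In case (B), put $h=\tau|z|\nu$ and $y=v+h$. If $|h|\le\br v/2$, Taylor's formula bounds $\Av(\omega(y)-\omega(v))$ by $C|h|^2\br v^{-2}\omega(v)$. If $|h|>\br v/2$ and $\br y\ge\br v/2$, the same quantity bounds $\omega(y)$. These two regions contribute at most $C\omega(v)$.

In the remaining region, $|y|<\br v/2<|h|\le|z|$. Since $h\perp z$,
\[
|v_*|\ge|z+h|-|y|\ge\sqrt{|z|^2+|h|^2}-|h|\ge(\sqrt2-1)|z| .
\]
Hence $F_*|z|^\gamma\le C(\tau/|h|)^{q-\gamma}\le C\tau^q\omega(v)$. After averaging over $\nu$, the map $z\mapsto h$ sends $dz$ to $\tau^{-3}dh$. This region therefore contributes at most
\[
C\omega(v)\int\tau^{q-3}d\mathsf b\int\omega(y)\,dy\le C\omega(v).
\]

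{\it (vi)} The odd moments of $\nu$ vanish, and $\Av(\nu\otimes\nu)=\frac12(I-z\otimes z/|z|^2)$. Taylor's formula gives
\begin{multline*}
\Big||z|^\gamma\Av\big(G(v+\tau|z|\nu)-G(v)\big)-\tfrac14\tau^2a(z):\nabla^2G(v)\Big|\\
\le C\tau^4|z|^{4+\gamma}\int_0^1\Av|\nabla^4G(v+s\tau|z|\nu)|\,ds .
\end{multline*}
By \eqref{push} and $\psi(v)\le C\psi(y)\br z^2$, this remainder contributes at most $C\varepsilon_b|F|_6|\nabla^4G|_8$.

Next, up to $O(\sin^4\frac\theta2)$, the three quantities
\[
\tau^2k^{-3-\gamma},\qquad k^{-3-\gamma}-1,\qquad\log(1/k)
\]
equal $\sin^2\frac\theta2$ multiplied by $1$, $\frac{3+\gamma}2$ and $\frac12$ respectively. By \eqref{norm}, the coefficient of $a_F:\nabla^2G$ and the kernel $c$ agree with those of (L) up to factors $1+O(\varepsilon_b)$. We conclude with \eqref{w2}. \qed

\medskip\noindent{\bf Proof of Lemma \ref{split}.}
In case (L), insert $f=m+e$ in the operators of \eqref{IL}. By \eqref{byg}, the terms containing $e$ are at most
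\[
\int\big(g|\cL_e\psi|+\psi|\cA_eg|\big)dv .
\]
Here $p=\gamma+2$. So \eqref{Lpsi}, \eqref{diff} and \eqref{w2} bound this by $C|e|_2[g]$.

In case (B) we use two bounds for $E$. Write $f'-f=(g'-g)-(u'-u)$. Convexity gives $\Theta(u')-\dot\Theta(u')(u'-u)\le\Theta(u)$, and therefore
\begin{equation}\label{E1}
E\le(\psi'-\psi)\,\Theta(u)+\psi'\dot\Theta(u')(g'-g).
\end{equation}
Dropping instead the negative terms of $E$ and using \eqref{byg}, we get
\begin{equation}\label{E2}
E\le\psi'g' .
\end{equation}
Restrict \eqref{IB} to $\theta>1/n$ and $k|z|>1/n$. These conditions, like $|v'-v|\le1$, do not depend on $\nu$. Write $f_*=m_*+e_*$ and distinguish three parts. In each of them the terms below are separately integrable, because $\Theta(u)$ and $\dot\Theta(u)$ are bounded with compact support.

{\it The part with $m_*$.} Use \eqref{E1}, and apply Lemma \ref{CV} to its second term. Let $n\to\infty$, using dominated convergence and Lemma \ref{Abound}. The upper bound obtained is
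\[
\int\big[\Theta(u)\cL_m\psi-\psi\,\dot\Theta(u)\cA_mg\big]dv .
\]

{\it The part with $e_*$ and $|v'-v|\le1$.} Use \eqref{E1} again. By \eqref{geo}, \eqref{bz}, \eqref{diff} and $\Theta(u)\le g$, its first term contributes at most
\[
C\iint e_*\,g\,\big(|z|^p+|v||z|^{p-1}\big)dvdv_* .
\]
Lemma \ref{CV} turns the condition $|v'-v|\le1$ into $\tau|z|\le1$. In the limit, the second term thus contributes at most $|\cA^0_eg|_2$.

{\it The part with $e_*$ and $|v'-v|>1$.} By \eqref{E2} and Lemma \ref{CV}, this part is at most $|\cA^-_eg|_2$.

By \eqref{w2} and Lemma \ref{Abound}, the last two parts are bounded by $C|e|_2[g]$. \qed

\section{Appendix}\label{S6}

\noindent{\bf Proof of Example \ref{ex}.}
We may assume $\alpha\le2$. Let $g\ge0$ be the homogeneous solution of \cite{V98}, and let $S=\int v\otimes v\,f_0\,dv-I$. By \cite{V98,MPX}, the function $H=g/\sqrt\mu$ is locally bounded in time with values in $L^2$, and it solves
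\[
\partial_tH+\big(2\mathcal H-3-\Delta_{\mathbb S^2}\big)H=-e^{-12t}PH,\qquad
P=\sum_{i,j}S_{ij}a_i^+a_j^+,
\]
where $a_j^\pm=v_j/2\mp\partial_j$. The eigenvalues of $S$ lie in $(-1,2)$, so its operator norm $\sigma_0$ is less than $2$.

We repeat the spectral estimate of \cite{MPX,LX} with a positive index. Let $H_n$ be the component of $H$ in the eigenspace $\mathcal H=n+\frac32$. On this space,
\[
\sum_j\|a_j^-U\|^2=n\|U\|^2,\qquad\sum_j\|a_j^+U\|^2=(n+3)\|U\|^2 .
\]
The operator $P$ raises $n$ by $2$, and by duality $\|PH_{n-2}\|\le\sigma_0(n+1)\|H_{n-2}\|$.

Set $y_n=(n+1)^{\alpha/2}e^{(2-\sigma_0)nt}\|H_n\|$, with $y_{-1}=y_{-2}=0$. Since $-\Delta_{\mathbb S^2}\ge0$,
\[
\tfrac12\tfrac{d}{dt}y_n^2\le-\sigma_0n\,y_n^2+\sigma_0(n+C)\,y_ny_{n-2}.
\]
Summing over $n\le M$ gives $\frac d{dt}\sum_{n\le M}y_n^2\le C\sum_{n\le M}y_n^2$, uniformly in $M$. Hence
\[
\sum_n(n+1)^\alpha e^{2(2-\sigma_0)nt}\|H_n(t)\|^2\le Ce^{Ct}\|H(0)\|^2_{Q^\alpha}.
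\]
It follows that $H\in C([0,\infty);L^2)$ and that $H(t)\in S^{1/2}_{1/2}$ for $t>0$. Moreover
\[
[g(t)]\le C\|H(t)\|_{Q^2}\le C_T\,t^{-1+\alpha/2}\qquad(0<t\le T).
\]
Thus $g\in\cX_T$ for every $T$. It is a renormalized solution by the chain rule, and the only one by Theorem \ref{main}. \qed

\medskip\noindent{\bf Renormalized solutions.}
The solutions of \cite{AV1,AV2} are weakly continuous in time, conserve mass, and satisfy the energy and entropy inequalities. For $t>0$ they satisfy the inequality in \eqref{ren} for all $\beta\in C^2$ with
\[
\beta(0)=0,\qquad0<\dot\beta(s)\le C/(1+s),\qquad\ddot\beta<0 .
\]
If $\beta$ is as in Definition \ref{def}, then $\beta(s)+\delta s/(1+s)$ belongs to this class. The inequality is linear in $\beta$, so we may let $\delta\to0$.

Weak continuity, the entropy inequality and the strict convexity of $s\log s$ give $f(t)\to f_0$ in $L^1_{\rm loc}$ as $t\to0$. This provides the initial term in \eqref{ren}.

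Finally, in case (L) the entropy dissipation is finite at a.e. $(t,x)$. At such a point $\sqrt f\in H^1_{\rm loc}(\R^3_v)$, by \cite{D}. These solutions therefore satisfy Definition \ref{def}.

\end{document}
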